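# Rates of maximum likelihood estimation for dynamical systems with neutral directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the rate and limit law of the maximum likelihood estimator (MLE) for deterministic systems that have a neutral direction and are observed with Gaussian noise of fixed size. For hyperbolic flows satisfying a nonintegrability condition and a Hölder condition, we prove that the Fisher information per observation is finite at every noise level. For identifiable families the MLE is then asymptotically normal and efficient at rate $n^{-1/2}$. Examples include geodesic flows on negatively curved surfaces, all mixing volume-preserving Anosov flows in dimension three, and small perturbations of these. With three neutral directions there can be a phase transition. We exhibit an exponentially mixing family whose MLE has error $n^{-1/2}$ under strong noise and $n^{-3/2}$, up to logarithms, under weak noise.

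## 1. Introduction

Deterministic models are often fitted to a single trajectory, sampled at regular times and corrupted by measurement error. McGoff, Mukherjee, Nobel and Pillai [18] proved that maximum likelihood is consistent in this situation for a class of systems that includes Axiom A diffeomorphisms. They asked for rates of convergence and a central limit theorem. We take up that question for differential equations and for related maps.

A sampled flow is never uniformly hyperbolic, because displacements along the orbit are neither expanded nor contracted. This neutral direction affects the rate itself. Changing the speed of a flow by $\delta$ moves the $k$th sample by about $k\delta$. If the trajectory were otherwise known, $n$ observations would carry information of order $n^3$ about the speed, and for a periodic orbit the speed can indeed be estimated with error $n^{-3/2}$. A chaotic orbit, however, admits short detours that rejoin it with a shift in time, and noise hides some of them. The rate depends on whether these hidden shifts can imitate a slow drift.

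Our first main result (Theorem 4.1) shows that for a broad class of hyperbolic flows they can, however weak the noise. The information grows only linearly in $n$, the model is locally asymptotically normal, and the global MLE is efficient. The parameter may enter the vector field, the observation function and the noise level.

Our second main result (Theorem 5.4) shows that rapid mixing alone does not explain this. For an explicit exponentially mixing family with three neutral directions, the central limit theorem holds under strong noise and fails under weak noise, where the MLE converges at nearly the rate $n^{-3/2}$.

A rough count suggests why dimension matters. A shift of size $\eta$ goes unnoticed for about $\eta^{-2}$ steps. With $k$ neutral directions, a detour produces so small a shift with probability about $\eta^k$. Such detours are therefore plentiful when $k=1$ and scarce when $k=3$.

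### 1.1. Previous work

Asymptotic normality for hidden Markov models was proved in [1, 14] under positivity assumptions on the hidden chain that deterministic dynamics cannot satisfy. Limit theorems for directly observed Gibbs measures appear in [9]. For noisy deterministic systems, consistency results are given in [18] and, for posterior distributions, in [17]. Scaling laws for estimation errors were investigated in [12], and the rate $n^{-3/2}$ for a sinusoid in noise is classical [11]. To our knowledge, no limit law was available for the MLE of a chaotic flow observed with fixed noise.

Our argument needs a conditional mixing property. Related properties are known for expanding and uniformly hyperbolic maps [5, 20], and for absolutely regular Markov signals [25].

Several ingredients are borrowed.

- Cancellation through the temporal distance function goes back to Chernov [7] and Dolgopyat [10]; see [6] for later work.
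- The statistical role of homoclinic detours was identified by Lalley [15].
- Our two-copy argument uses Nummelin's splitting [19].
- The Sobolev estimate in Section 6.4 is of the type used by Tsujii [24].
- The treatment of the likelihood ratio field follows Ibragimov and Has'minskii [13].

### 1.2. Organization

Section 2 describes the model. Section 3 gives statistical conditions for asymptotic normality, and Section 4 gives dynamical conditions on flows that imply them. Section 5 contains examples, including the phase transition. Proofs are in Section 6, and open questions are in Section 7.

## 2. Setting and notation

Let $\Theta\subset\mathbb R^d$ be compact, with the true parameter $\theta_0$ in its interior. For each $\theta$ in a neighborhood of $\Theta$ we are given a measurable map $T_\theta$ of a space $\mathsf X$, an invariant probability measure $\mu_\theta$, a function $h_\theta:\mathsf X\to\mathbb R^D$ and a noise level $\sigma_\theta$. We assume that $h_\theta$, $\sigma_\theta$ and $1/\sigma_\theta$ are uniformly bounded. Under $\mathbb P_\theta$,
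$$
X_0\sim\mu_\theta,\qquad X_k=T_\theta^kX_0,\qquad Y_k=h_\theta(X_k)+\sigma_\theta W_k,
$$
where the $W_k$ are independent standard Gaussian vectors, independent of $X_0$. Write $y_i^j=(y_i,\dots,y_j)$, and let $g_\theta(\cdot\mid x)$ be the density of $Y_k$ given $X_k=x$. The likelihood is
$$
p_\theta(y_0^n)=\int\prod_{k=0}^n g_\theta(y_k\mid T_\theta^kx)\,d\mu_\theta(x),
$$
and the MLE $\hat\theta_n$ is any measurable maximizer of $p_\theta(Y_0^n)$ over $\Theta$.

Positive constants $c,C$ may change from line to line and are uniform in $\theta$. We write $O(\ell^{-\infty})$ for a quantity that is $O(\ell^{-N})$ for every $N$.

If $(A,B,E)$ has density $p$, set
$$
\bar p(a,b,e)=\frac{p(a,e)\,p(b,e)}{p(e)},\qquad \beta(A;B\mid E)=\|p-\bar p\|_1 .
$$
This coefficient is symmetric in $A$ and $B$. It equals the expected $L^1$ distance between the conditional densities of $A$ given $(B,E)$ and given $E$. Hence
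$$
\beta(A;(B,B')\mid E)\le\beta(A;B\mid E)+\beta(A;B'\mid B,E).\tag{2.1}
$$
Changing $p$ by $\epsilon$ in $L^1$ changes $\beta$ by at most $4\epsilon$.

## 3. Asymptotic normality of MLE

The first two conditions below are required uniformly on a neighborhood of $\Theta$.

**(A1) Polynomial sensitivity.** The likelihood is $C^4$ in $\theta$, and for $|\gamma|\le4$,
$$|\partial_\theta^\gamma p_\theta(y_0^n)|\le C(2+n+|y_0^n|)^C\,p_\theta(y_0^n).$$

**(A2) Conditional mixing.** Uniformly in $J\subset\{1,\dots,\ell-1\}$,
$$\beta_\theta\bigl(Y_0;Y_\ell\mid (Y_j)_{j\in J}\bigr)=O(\ell^{-\infty}).$$

**(A3) Identifiability.** No other $\theta\in\Theta$ gives the process $(Y_k)$ the same law as $\theta_0$. For each $u\ne0$ there is $k$ such that the directional derivative $\partial_up_{\theta_0}(y_0^k)$ is not identically zero.

**Theorem 3.1.** *Under (A1) and (A2), the limit*
$$I=\lim_n n^{-1}\operatorname{Cov}_{\theta_0}\bigl(\nabla\log p_{\theta_0}(Y_0^n)\bigr)$$
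*exists and is finite. Under $\mathbb P_{\theta_0}$, the normalized score $U_n=n^{-1/2}\nabla\log p_{\theta_0}(Y_0^n)$ converges in law to $N(0,I)$, and for every $u$,*
$$
\log\frac{p_{\theta_0+u/\sqrt n}(Y_0^n)}{p_{\theta_0}(Y_0^n)}=u^\top U_n-\tfrac12u^\top Iu+o_{\mathbb P}(1).\tag{3.1}
$$
*If (A3) also holds, then $I$ is positive definite,*
$$
\sqrt n(\hat\theta_n-\theta_0)=I^{-1}U_n+o_{\mathbb P}(1)\Longrightarrow N(0,I^{-1}),
$$
*and $\sup_n\mathbb P_{\theta_0}(\sqrt n\,|\hat\theta_n-\theta_0|>R)=O(R^{-\infty})$.*

**Remark 3.2.** The tail bound gives almost sure consistency and convergence of all moments. By (3.1) and the convolution and local asymptotic minimax theorems [13, Chapter II], the MLE is efficient, and no estimator improves on the rate $n^{-1/2}$ locally uniformly.

## 4. Statistical properties of hyperbolic flows

### 4.1. Conditions and main theorem

Let $\mathsf X$ be a compact manifold. Suppose that the vector fields $V_\theta$, the functions $h_\theta$ and the numbers $\sigma_\theta$ are $C^\infty$ in all variables. Let $\Phi_t=\Phi_t^\theta$ be the flow of $V_\theta$, and put $T_\theta=\Phi_1^\theta$.

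**(F1) Hyperbolicity.** The flow has a transitive Axiom A attractor $\Lambda_\theta$, depending continuously on $\theta$, which is not a fixed point or a periodic orbit. The measure $\mu_\theta$ is its SRB measure.

**(F2) Regularity of holonomy.** Locally uniformly in $\theta$, the strong stable holonomies between local weak unstable leaves are $\alpha$-Hölder for some $\alpha\in(1/2,1]$.

Let $W^s,W^u$ denote strong stable and unstable leaves. For $x\in\Lambda_\theta$, $x'\in W^s_{\rm loc}(x)\cap\Lambda_\theta$ and $y\in W^u_{\rm loc}(x)$, the *temporal distance* $\mathcal T(x,x',y)$ is the small time $t$ for which $W^s_{\rm loc}(y)$ meets $\Phi_tW^u_{\rm loc}(x')$.

**(F3) Nonintegrability.** Every nonempty open subset of $\Lambda_\theta$ contains a triple with $\mathcal T\neq0$.

**Theorem 4.1.** *If (F1) and (F2) hold near $\Theta$ and (F3) holds on $\Theta$, then (A1) and (A2) hold. Thus Theorem 3.1 applies for every observation function and every noise level.*

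Condition (F3) is used only in Proposition 4.2, whose conclusion holds on a neighborhood. If $\Theta$ is a sufficiently small neighborhood of $\theta_0$, it is therefore enough to assume (F3) at $\theta_0$.

### 4.2. Symbolic coding

By compactness we may work near one parameter $\theta_*$. We use the following facts from [2, 4, 8] and [23, Sections 9–12].

There is a mixing shift of finite type $(\Sigma,S)$ and, for $\theta$ near $\theta_*$, a coding map $\pi:\Sigma\to\Lambda_\theta$ and a roof function $r>0$ with $\Phi_{r(\omega)}\pi\omega=\pi S\omega$. Let $\nu$ be the Gibbs measure of minus the logarithm of the unstable Jacobian, a potential of pressure zero. Then $\mu_\theta$ is the law of $\Phi_s\pi\omega$ under normalized $\nu\times\mathrm{Leb}$ on $\{0\le s<r(\omega)\}$. The maps $\pi$, $r$ and the potential are $C^4$ functions of $\theta$ with values in Hölder spaces.

After sliding $\pi$ along the flow, we may assume that $r$ depends only on $\omega_{\le0}$. This follows from Sinai's lemma [3, Lemma 1.6], with an average along the past to restore positivity. Put $q(\omega)=\nu(\omega_0\mid\omega_{<0})$. By perturbation theory for transfer operators, $\log q$ is Hölder and $C^4$ in $\theta$, and $\nu$ is $C^4$ as a functional on Hölder functions.

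A *path* is a sequence $\omega$ together with crossing times $t_{j+1}=t_j+r(S^j\omega)$. A word whose last letter has index $j$ *ends* at time $t_{j+1}$. Let $\chi_0$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[r_0,\infty)$, where $0<r_0\le\min r$. Define
$$H(\omega,t)=h_\theta(\Phi_t\pi\omega)\,[\chi_0(t)-\chi_0(t-r(\omega))].$$
The signal along the path is
$$
m(t)=h_\theta(\Phi_{t-t_0}\pi\omega)=\sum_jH(S^j\omega,t-t_j).\tag{4.1}
$$
There is $\rho<1$ such that changing $\omega$ outside $[-j,j]$ changes $\log q$, $r$ and each $t$-derivative of $H$ by $O(\rho^j)$. The same holds for their $\theta$-derivatives up to order four.

### 4.3. Time slips

Let $\mathsf a,\mathsf b$ be admissible words of equal length, with the same first letter and the same last letter. If $\omega'$ is obtained from $\omega$ by replacing one occurrence of $\mathsf a$ by $\mathsf b$, its *slip* is
$$\Delta=\sum_j[r(S^j\omega')-r(S^j\omega)].$$

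**Proposition 4.2.** *Assume (F1) and (F2), and assume (F3) at $\theta_*$. There are words $\mathsf a,\mathsf b$ and constants $c,\eta_0>0$ with the following property. For all $\theta$ near $\theta_*$, all $\eta\le\eta_0$ and every past $\omega_{\le0}$ whose last letters spell $\mathsf a$,*
$$
\nu(\eta\le\Delta\le2\eta\mid\omega_{\le0})\ge c\,\eta^{1/\alpha}.
$$

The proof of Theorem 4.1 depends on the inequality $1/\alpha<2$.

## 5. Examples

### 5.1. Flows

Condition (F2) holds if, for some $t>0$ and $\alpha\in(1/2,1)$,
$$\|D\Phi_t|E^s_x\|\,\|D\Phi_t|E^u_x\|^\alpha<1\quad\text{for all }x;$$
see [22]. This inequality, and the resulting Hölder constants, persist under small perturbations.

**Example 5.1 (Geodesic flows).** The inequality holds for geodesic flows with sectional curvature in $(-4,-1]$, and for all negatively curved surfaces. Contact Anosov flows satisfy (F3), since to leading order $\mathcal T$ is the differential of the contact form evaluated on the two displacements [16, Appendix B]. Theorem 4.1 therefore covers every smooth family sufficiently close to such a geodesic flow. The other members of the family need not be contact or volume preserving.

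**Example 5.2 (Dimension three).** A volume-preserving Anosov flow on a 3-manifold satisfies (F2) for every $\alpha<1$. If it is mixing, it also satisfies (F3).

Indeed, suppose $\mathcal T$ vanishes on an open set $O$, and let $O'$ be a ball with closure in $O$. By invariance and additivity, $\mathcal T(x,x',\cdot)$ is locally constant near every $y$ whose orbit visits $O'$ at a late time. The remaining $y$ form a compact set that is porous, by bounded distortion, and so has dimension less than one. A function that is locally constant off such a set and $\alpha$-Hölder for all $\alpha<1$ is constant. Thus $\mathcal T\equiv0$. By [21, Theorem 3.7], the flow is then a constant-time suspension, which is not mixing.

A constant-time suspension has a smooth eigenfunction. If $V_\theta=\theta V$ and this eigenfunction is observed, the data are a sinusoid in noise and the rate is $n^{-3/2}$ [11]. Within this class of flows, the information is therefore finite for all smooth families and observations exactly when the flow is mixing.

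**Example 5.3 (Identifiability).** Suppose $h$ is a fixed embedding and $\sigma$ is fixed. Then (A3) holds if, on $\Lambda_{\theta_0}$, we have $T_\theta\not\equiv T_{\theta_0}$ for $\theta\ne\theta_0$ and $\partial_uT_{\theta_0}\not\equiv0$ for $u\ne0$. This includes the speed parameter $V_\theta=\theta V$.

For the first part of (A3), deconvolution recovers the law of $(X_0,X_1)$ from that of $(Y_0,Y_1)$. For the second, suppose $\partial_up_{\theta_0}(y_0^1)\equiv0$. Then $\partial_u\mathbb E_\theta F(h(X_0),h(X_1))=0$ at $\theta_0$ for trigonometric polynomials $F$. By the coding, this derivative is continuous in the $C^2$ norm of $F$, so it vanishes for all smooth $F$. Put $v=\partial_u(h\circ T_{\theta_0})$ and take
$$F(h(x),h(x'))=\langle h(x')-h(T_{\theta_0}x),v(x)\rangle.$$
This gives $\int|v|^2d\mu_{\theta_0}=0$, a contradiction.

### 5.2. A phase transition with three neutral directions

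Let $\mathsf X=[0,1)^4\times(\mathbb R/2\pi\mathbb Z)^3$ with normalized Lebesgue measure, and let $\Theta=[-1,1]^3$. Define
$$
T_\theta(x,\psi)=(2x\bmod1,\ \psi+Q(x)+\theta),\qquad h(x,\psi)=(x,e^{i\psi_1},e^{i\psi_2},e^{i\psi_3})\in\mathbb R^{10},
$$
where $Q$ is the Hopf map
$$
Q(x)=\bigl(x_1x_3+x_2x_4,\ x_2x_3-x_1x_4,\ \tfrac12(x_1^2+x_2^2-x_3^2-x_4^2)\bigr).
$$
Its derivative satisfies $DQ(v)DQ(v)^\top=|v|^2\mathrm{Id}$. The noise level $\sigma$ is known.

**Theorem 5.4.** *Each $T_\theta$ is exponentially mixing for $C^1$ observables. Moreover, there are $0<\sigma_0<\sigma_1$ such that the following hold.*

(a) *If $\sigma\ge\sigma_1$, then (A1)–(A3) hold. In particular, the optimal rate is $n^{-1/2}$ and the MLE is asymptotically normal.*

(b) *If $\sigma\le\sigma_0$, then $\mathbb P_{\theta_0}(|\hat\theta_n-\theta_0|>n^{-3/2}\log^4n)=O(n^{-\infty})$.*

The exponent in (b) is optimal. Even if $X_0$ is revealed, the mean vectors under $\theta$ and $\theta'$ differ by only $O(n^{3/2}|\theta-\theta'|)$.

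## 6. Proofs of the main results

### 6.1. Proof of Theorem 3.1

The following interpolation lemma is used here and again in Section 6.3.

**Lemma 6.1.** *Let $p_t$ be positive densities of a triple, $C^k$ in a parameter $t$ that ranges over a ball $O$ of radius $\varrho$. Suppose*
$$\|\partial^\gamma p_t/p_t\|_{L^s(p_t)}\le C_sb^{|\gamma|}\qquad(|\gamma|\le k,\ s<\infty).$$
*If $O'\subset O$ is a ball of half the radius and $|\gamma|<k$, then*
$$
\varrho^{|\gamma|}\sup_O\|\partial^\gamma(p_t-\bar p_t)\|_1\le C\Bigl(\sup_{O'}\|p_t-\bar p_t\|_1+(\varrho b)^k\Bigr).
$$

*Proof.* By Jensen's inequality, the marginals of $p_t$ satisfy the same bounds. The ratio $\partial^\gamma\bar p_t/\bar p_t$ is a polynomial in the corresponding ratios for three marginals, and each of these has the same law under $\bar p_t$ as under $p_t$. Hölder's inequality gives $\|D^k(p_t-\bar p_t)\|_1\le Cb^k$.

Thus $p_t-\bar p_t$ is within $C(\varrho b)^k$ of its Taylor polynomial of degree $k-1$, with the corresponding bounds for derivatives. The coefficients of a polynomial of bounded degree are controlled by its values on $O'$. ∎

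**Step 1: derivatives are local.** Let $p$ be the density of $(Y_0,Y_\ell,Y_1^{\ell-1})$. Then
$$
D_\ell:=\log p_\theta(Y_\ell\mid Y_0^{\ell-1})-\log p_\theta(Y_\ell\mid Y_1^{\ell-1})=\log(p/\bar p).
$$
Apply Lemma 6.1 with $k=4$, $b=\ell^C$ and $\varrho=\ell^{-N}$ for arbitrary $N$. By (A1) and (A2), $\|\partial^\gamma(p-\bar p)\|_1=O(\ell^{-\infty})$ for $|\gamma|\le3$. Now
$$
\frac{\partial^\gamma p}{p}-\frac{\partial^\gamma\bar p}{\bar p}=\frac{\partial^\gamma(p-\bar p)}p-\frac{\partial^\gamma\bar p}{\bar p}\cdot\frac{p-\bar p}p .
$$
The ratios on the left have polynomially bounded moments of all orders. Hence their difference exceeds $\ell^{-N}$ with probability $O(\ell^{-\infty})$, and so is $O(\ell^{-\infty})$ in every $L^s(\mathbb P_\theta)$. The same follows for $\partial^\gamma D_\ell$ when $1\le|\gamma|\le3$.

Extend $(Y_k)$ to a two-sided stationary process. As $\ell\to\infty$, the variable $\partial^\gamma\log p_\theta(Y_k\mid Y_{k-\ell}^{k-1})$ converges in every $L^s$, with error $O(\ell^{-\infty})$, to a stationary limit $l_k^\gamma$. Therefore, uniformly in $\theta$,
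$$
\Bigl\|\partial^\gamma\log p_\theta(Y_0^n)-\sum_{k=0}^nl_k^\gamma\Bigr\|_{L^s(\mathbb P_\theta)}\le C_s,\qquad1\le|\gamma|\le3.\tag{6.1}
$$

**Step 2: mixing.** Repeated use of (2.1) and (A2) gives, for every $k$,
$$\beta(Y_{-k}^0;Y_j^{j+k})\le\sum_{i,i'\ge0}O\bigl((j+i+i')^{-\infty}\bigr)=O(j^{-\infty}).$$
So $(Y_k)$ is ergodic and strongly mixing faster than every polynomial. The moment inequality for bounded strongly mixing sequences [26] gives, for bounded $f$ and fixed $k$,
$$
\Bigl\|\sum_{j<n}\bigl(f(Y_j^{j+k})-\mathbb E_\theta f\bigr)\Bigr\|_{L^s(\mathbb P_\theta)}\le C\sqrt n.\tag{6.2}
$$

**Step 3: the local expansion.** The first derivatives $l_k=(l_k^\gamma)_{|\gamma|=1}$ are stationary ergodic martingale differences. Put $I=\mathbb E_{\theta_0}l_0l_0^\top$. Passing to the limit in the information identity shows that the second derivatives have mean $-I$.

By (6.1), the martingale central limit theorem and the ergodic theorem, the normalized information tends to $I$, the score $U_n$ tends in law to $N(0,I)$, and $n^{-1}\nabla^2\log p_{\theta_0}\to-I$ in probability.

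Let $R_n(u)$ be the likelihood ratio in (3.1). Write $\log R_n(tu)=P_n(t)+E_n(t)$, where $P_n$ is the quadratic Taylor polynomial at $t=0$. By (6.1),
$$
\mathbb E_{\theta_0}\int_0^1R_n(tu)\,|E_n'''(t)|\,dt=O(n^{-1/2}).
$$
Until $|E_n|$ first reaches $1$, we have $R_n(tu)\ge\exp(-1-\max_{[0,1]}|P_n|)$, and this maximum is tight. Hence the supremum of $|E_n|$ up to that time tends to zero in probability. It follows that $E_n(1)\to0$ in probability, which is (3.1).

**Step 4: the estimator.** By (A3), for some $k$ the partial derivatives of $p_{\theta_0}(y_0^k)$ are linearly independent. So there is a bounded vector function $f$ of finitely many observations for which $\theta\mapsto\mathbb E_\theta f$ has injective differential at $\theta_0$. By (A3) and compactness, we can add finitely many coordinates so that
$$|\mathbb E_\theta f-\mathbb E_{\theta_0}f|\ge c|\theta-\theta_0|$$
on a neighborhood of $\Theta$.

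Suppose $u^\top Iu=0$. By (6.1), the score in direction $u$ is bounded in $L^2$. Its covariance with the sum in (6.2) is $n\,\partial_u\mathbb E_{\theta_0}f$, which is therefore $O(\sqrt n)$. Hence $u=0$, and $I$ is positive definite.

By (6.2), the sample mean of $f$ tests $\theta_0$ against $\theta_0+u/\sqrt n$ with both errors $O(|u|^{-\infty})$. The Cauchy–Schwarz inequality gives $\mathbb E_{\theta_0}R_n(u)^{1/2}=O(|u|^{-\infty})$. Put $F_n=R_n^{1/(2d)}$. By (6.1) and Burkholder's inequality,
$$
\mathbb E_{\theta_0}|\nabla F_n(u)|^{2d}=C\,\mathbb E_{\theta}\bigl|n^{-1/2}\nabla\log p_\theta\bigr|^{2d}\le C,\qquad\theta=\theta_0+u/\sqrt n.\tag{6.3}
$$

Let $O$ be a unit cube at distance $R$ from the origin, and let $A\ge1$. Suppose $\|\nabla F_n\|_{L^{2d}(O)}\le A$ and $\sup_OF_n\ge1$. By Morrey's inequality, $F_n\ge1/2$ on a set of volume $cA^{-2d}$. Thus
$$\mathbb P_{\theta_0}\bigl(\sup_OR_n\ge1\bigr)\le CA^{-2d}+C_NA^{2d}R^{-N}.$$
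Take $A^{2d}=R^{N/2}$ and sum over cubes. Since $R_n\ge1$ at its maximizer, this proves the tail bound.

By (6.3) and Morrey's inequality, $F_n$ is also tight in the uniform topology on compact sets. The asserted expansion of $\hat\theta_n$ now follows from (3.1) and the argmax theorem. ∎

### 6.2. Sensitivity and slips for flows

**Proof of (A1).** Parametrize the initial phase by $t_0=-ur(\omega)$, with $u\in[0,1]$. Then $p_\theta(y_0^n)=\iint G\,du\,d\nu$, where $G$ is $r/\nu(r)$ times the Gaussian density with means (4.1). Only indices $|j|\le N:=C(n+1)$ contribute to these means, and the $\theta$-derivatives of the corresponding $t_j$ are $O(N)$.

Put $A=2+n+|y_0^n|$. The derivatives of $\log G$ are $O(A^C)$. Moreover, $\log G$ and its derivatives change by $O(A^C\rho^i)$ when $\omega$ is changed outside $[-N-i,N+i]$.

Let $G_i$ be $G$ evaluated at a fixed representative of each cylinder on that interval. For $i\ge i_0=\lceil C\log A\rceil$, we have $G_i\asymp G$ and $|\partial^\gamma(G_{i+1}-G_i)|\le CA^C\rho^iG$. The measure of a cylinder $[v]$ is the $\nu$-integral of a product of $|v|$ factors $q$. Bounded distortion therefore gives $|\partial^\gamma\nu[v]|\le C|v|^4\nu[v]$. Differentiating
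$$\int G\,d\nu=\int G_{i_0}\,d\nu+\sum_{i\ge i_0}\int(G_{i+1}-G_i)\,d\nu$$
term by term proves (A1). ∎

**Proof of Proposition 4.2.** For a past $\omega^-$, let $P(\omega^-)$ be the set of points $\pi(\omega^-\omega^+)$. Backward crossing times do not depend on $\omega^+$, so this set lies in one strong unstable leaf. It is the projection along the flow of an unstable fiber of a Markov rectangle.

A cylinder of futures has conditional probability comparable to the inverse unstable Jacobian. Its image has leaf volume at most a constant times that quantity. Hence the image of $\nu(\cdot\mid\omega^-)$ dominates a constant multiple of leaf volume on $P(\omega^-)$.

For two pasts with the same last letter, put
$$\mathcal D(\omega^+)=\sum_{j\ge0}\bigl[r(S^j(\tilde\omega^-\omega^+))-r(S^j(\omega^-\omega^+))\bigr].$$
Then $\Phi_{\mathcal D}\pi(\tilde\omega^-\omega^+)$ lies on the strong stable leaf of $\pi(\omega^-\omega^+)$. Thus $\mathcal D$ is the time coordinate of a stable holonomy. It is an $\alpha$-Hölder function on $P(\omega^-)$, and its increments are temporal distances up to sign.

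Apply (F3) at $\theta_*$ to a small flow box over the interior of a rectangle. This gives two pasts and a ball in the interior of $P(\omega^-)$ on which $\mathcal D$ is not constant. Choose $\omega_*^+$ so that $\mathcal D-\mathcal D(\omega_*^+)$ takes both signs on this ball.

Let $\mathsf a_0,\mathsf b_0$ have the same length and first letter, and end with long suffixes of $\omega^-$ and $\tilde\omega^-$ respectively. Let $\mathsf e$ be a long word that can precede them. Let $\mathsf c$ begin with a long prefix of $\omega_*^+$ and be able to precede $\mathsf e$. Set
$$
\mathsf a=\mathsf e\,\mathsf b_0\,\mathsf c\,\mathsf e\,\mathsf a_0,\qquad\mathsf b=\mathsf e\,\mathsf a_0\,\mathsf c\,\mathsf e\,\mathsf b_0 .
$$
Pass from $\mathsf a$ to $\mathsf b$ by making the two replacements in turn. The roof terms inside the replaced words cancel up to $O(\rho^{|\mathsf e|})$. The later terms give $\mathcal D(\omega^+)-\mathcal D(\omega_*^+)$, with an error that tends uniformly to zero as the words lengthen. Fix words that are long enough.

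Now take any past ending in $\mathsf a$ and any $\theta$ near $\theta_*$. Its set $P$ is the image of the original one under a homeomorphism uniformly close to the identity, obtained from stable holonomy and orbit equivalence. So $P$ contains a ball of fixed radius, which in turn contains two balls of equal fixed radius on which $\Delta>c_0>0$ and $\Delta<0$ respectively. On $P$, the slip is a constant plus a function of the form $\mathcal D$, and so is uniformly $\alpha$-Hölder.

Each segment joining a point of one small ball to its translate in the other contains a point where $\Delta=3\eta/2$. It therefore contains an interval of length $c\eta^{1/\alpha}$ on which $\eta\le\Delta\le2\eta$. Fubini's theorem completes the proof. ∎

### 6.3. Conditional mixing for flows

We prove (A2). The plan is to perturb the sampling clock slightly, prove mixing for the perturbed model, and extrapolate back to zero perturbation.

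Rescale so that $\sigma=1$, and let $\varphi$ denote standard Gaussian densities. Set the signal to zero at times in $\{1,\dots,\ell-1\}\setminus J$. Those observations become independent noise, so it suffices to bound $\beta(Y_0;Y_\ell\mid Y_1^{\ell-1})$. This replacement affects none of the estimates below.

Let $\ell$ be large. Since $1/\alpha<2$, we can fix $\delta>0$ with
$$
(\tfrac12+3\delta)(\tfrac1\alpha+\delta)<1-2\delta .\tag{6.4}
$$
In particular, $1/\alpha+5\delta<2$. Put
$$w=\lceil\log^2\ell\rceil,\qquad K=\lceil\ell^\delta\rceil,\qquad\epsilon_0=\ell^{-1/2-2\delta}.$$

*Clock perturbation.* Divide $\{1,\dots,\ell-1\}$ into $K$ consecutive segments, each of length $L\asymp\ell^{1-\delta}$. After the $i$th segment, advance the sampling clock by $\epsilon\zeta_i$. The $\zeta_i$ are independent, with a smooth density supported in $[0,1]$. Until the final step, $\epsilon\in[\epsilon_0,2\epsilon_0]$.

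*Truncation.* For each letter, fix an admissible *reference* past and future. In the truncated model, evaluate $q$, $r$ and $H$ at the sequence that agrees with $\omega$ on $[-w,w]$ and continues by reference sequences. The Hölder bounds are unchanged, and each function changes by $O(\rho^w)$. Start both models from the same $(\omega_{\le0},t_0)$ and couple their symbols. The laws of $Y_0^\ell$ then differ in $L^1$ by $O(\ell^C\rho^w)=O(\ell^{-\infty})$.

In the truncated model,
$$Z(t)=(\omega_{j-w-1}^{j+w},\,t-t_j),\qquad t_j\le t<t_{j+1},$$
is a Markov process that determines $m(t)$. Given $Z(0)=z$, let $\mathcal K(z;y,z')$ be the joint density of $Y_1^L$ and the *exit state* $Z(L+\epsilon\zeta)$. The next three lemmas concern this model.

For a word $v$ of length $w$, consider the path consisting of a reference past, then $v$ ending at time $s$, then symbols drawn from the chain. For a fixed $k_1\in[0,Cw]$, let $B_v(s)$ be the joint density of $Y_{k_1+1}^L$ and the exit state.

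**Lemma 6.2 (Smoothing).** *For $0\le s\le Cw$, we have $\|\partial_sB_v(s)\|_1\le Cw^{2/\delta}$.*

*Proof.* Let $\chi$ be a smooth cutoff of fixed shape, equal to one near the point in question. Put
$$\widehat B(\xi)=\int e^{i\xi s}\chi(s)B_v(s)\,ds.$$
By Fourier inversion, it suffices to bound $\int|\xi|\,\|\widehat B(\xi)\|_1\,d\xi$.

Frequencies $|\xi|\le w^{1/\delta}$ contribute $O(w^{2/\delta})$. Varying $s$ moves the mean vector at speed $O(\sqrt L)$ and translates the law of the exit time, which is smooth at scale $\epsilon$. Hence $\|\partial_s^kB_v\|_1\le C_k\epsilon^{-k}$, and frequencies $|\xi|\ge\ell^{1/2+3\delta}$ contribute $O(1)$. We show that $\|\widehat B(\xi)\|_1\le C|\xi|^{-3}$ in the remaining range.

*Finding slips.* Let $v$ end at index $0$. Put
$$n=\lceil|\xi|^{1/\alpha+\delta}\rceil,\qquad N=\lceil\log^2|\xi|\rceil.$$
Consider sites of length $|\mathsf a|$ ending at the indices $4w,8w,\dots,4nw$. By (6.4), they are all crossed before time $L/2$. Call a site *active* if it carries $\mathsf a$ or $\mathsf b$, and the slip from $\mathsf a$ to $\mathsf b$ in its context lies in $[\frac1{2|\xi|},\frac3{|\xi|}]$.

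Condition on the symbols at distance at least $2w$ before the end of a site. The site carries $\mathsf a$ with probability at least $c$. By Proposition 4.2, it is then active with probability at least $c|\xi|^{-1/\alpha}$. Here truncation changes slips and log-probabilities of $w$-letter words by only $O(w\rho^w)=o(1/|\xi|)$. Thus there are at least $N$ active sites, except with probability $\exp(-c|\xi|^\delta)$.

Exchanging $\mathsf a$ and $\mathsf b$ at sites does not affect which sites are active. Condition on $\zeta$ and on the sequence modulo exchanges at the first $N$ active sites. Let $n_j$ and $\Delta_j$ be their positions and slips, and let $\tau_j\in\{0,1\}$ indicate $\mathsf b$ at the $j$th one. The chain has memory $w$, so the $\tau_j$ are conditionally independent. Their probabilities lie in $[c,1-c]$ by bounded distortion.

*Separating the two effects of an exchange.* Put $\Delta(\tau)=\sum_j\tau_j\Delta_j$ and substitute $s=s'-\Delta(\tau)$. For fixed $s'$, the exit state no longer depends on $\tau$. The crossing times take the form
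$$
t_i=t_i^0+\sum_j\tau_jd_{ij}-e_i(\tau),\qquad e_i(\tau)=\sum_{j:\,n_j>i}\tau_j\Delta_j .
$$
Here $|d_{ij}|\le C\rho^{|i-n_j|}$, and $d_{ij}=0$ when $|i-n_j|>w+C$.

Let $m(\tau,\kappa)$ be the mean vector obtained from (4.1) with $e_i$ replaced by $\kappa e_i$, for $0\le\kappa\le1$. At $\kappa=0$ there are disjoint sets of observation times $E_1,\dots,E_N$ such that the mean on $E_j$ depends only on $\tau_j$, and the mean elsewhere does not depend on $\tau$. Changing $\tau_j$ moves the mean on $E_j$ by $O(1)$ in Euclidean norm.

Only $O(wn)$ coordinates depend on $\kappa$, and $|e_i|\le3N/|\xi|$. Therefore
$$|\partial_\kappa^jm|\le C_j\sqrt{wn}\,(N/|\xi|)^j\le C_j|\xi|^{-\delta j}.$$
Set $F(\tau,\kappa)=\chi(s'-\kappa\Delta(\tau))\,\varphi(y-m(\tau,\kappa))$. It remains to bound
$$\bigl\|\mathbb E_\tau\,e^{-i\xi\Delta(\tau)}F(\tau,1)\bigr\|_{L^1(dy)}$$
for $s'$ in an interval of bounded length.

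*Cancellation.* Expand $F$ about $\kappa=0$ to order $k=\lceil3/\delta\rceil$. The remainder is $O(|\xi|^{-3})$ in $L^1$. After expanding powers of the $e_i$, the Taylor polynomial is a sum of at most $|\xi|^C$ terms
$$a(\tau)\,(\partial^\gamma\varphi)(y-m(\tau,0)),$$
where $|\gamma|\le k$ and $a$ is bounded and depends on at most $2k$ of the $\tau_j$.

For such a term, at least $N-3k$ indices $j$ are involved in neither $a$ nor $\gamma$. Averaging over such a $\tau_j$ and integrating over the coordinates in $E_j$ gives the factor
$$
\bigl\|\mathbb P(\tau_j=0)\varphi_{j,0}+\mathbb P(\tau_j=1)e^{-i\xi\Delta_j}\varphi_{j,1}\bigr\|_1\le1-c .
$$
Indeed, the two Gaussian densities $\varphi_{j,0},\varphi_{j,1}$ have means at bounded distance, so they overlap, while $|\xi\Delta_j|\in[1/2,3]$. The Taylor polynomial thus contributes at most $|\xi|^C(1-c)^{N-3k}=O(|\xi|^{-\infty})$. ∎

From now on, put $\eta=w^{-3/\delta}$ and $M=\lceil C_1\log^2(1/\eta)\rceil$, with $C_1$ large. Let $r(v)$ be the duration of $v$ after its reference past. In any other context its duration is $r(v)+O(1)$.

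**Lemma 6.3 (Steering).** *Let a past $\lambda$ end at time $t$, and let $v$ be a word of length $w$. For every interval $O\subset t+r(v)+[M/2,2M]$ of length $\eta$, there is a word $u$ with $|u|\le CM$ such that $\lambda uv$ is admissible and ends at a time in $O$.*

*Proof.* Put $\eta_j=2^{-j}\eta_0$. By Proposition 4.2 and Hölder continuity, there is a word of length $O(j+1)$ containing $\mathsf a$ whose slip lies in $[0.9\eta_j,2.1\eta_j]$ in every context. Concatenate a large fixed number of these words at level $0$, and five at each further level until $\eta_j\le\eta/3$, using bounded connecting words. The total length is $O(\log^2(1/\eta))$.

Append a prefix of a fixed sequence and a bounded connector to $v$. Adding one letter to the prefix changes the end time by $O(1)$. We can therefore make the end time fall short of the right endpoint of $O$ by a bounded positive amount.

Now go through the levels in order, replacing $\mathsf a$ by $\mathsf b$ whenever this leaves a positive deficit. After level $j$ the deficit is at most $2.1\eta_j$. This follows by induction, since five replacements at level $j$ would add at least $4.5\eta_j>2.1\eta_{j-1}$. The final deficit is less than $\eta$. ∎

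**Lemma 6.4 (Splitting).** *There are nonnegative functions $F_-(z,y)$ and $F_+(y,z')$, and a number $\Gamma\le e^{CM}$, such that*
$$\mathcal K\ge F_-F_+,\qquad\mathbb P_z(\mathcal K\le\Gamma F_-F_+)\ge3/4\quad\text{for every }z.$$

*Proof.* Choose $k_0=\lceil Cw\rceil$ so that all symbols of $z$ have been crossed by time $k_0$, and put $k_1=k_0+M$. Parse a path as $\lambda uv\cdots$, where $\lambda$ ends at the first crossing after $k_0$, the word $u$ ends at the first crossing after $k_1$, and $v$ consists of the next $w$ symbols. The time $s$ at which $v$ ends lies in $k_1+r(v)+[-C,C]$. Partition this range into intervals $O$ of length $\eta$.

Let $A_\lambda(y)$ be the Gaussian density of $y_1^{k_1}$ with the following mean: on $[1,k_0]$, the signal of $\lambda$ followed by its reference future, and on $(k_0,k_1]$, zero.

Consider any concatenation $\lambda uv$ in which $v$ starts at time $k_1+O(1)$ and ends at time $s$. Let $\mathcal K_{\lambda uv}$ be the conditional density of $(y,z')$. Given the same continuation and the same $\zeta$, this path and the path defining $B_v(s)$ have the same exit state. At time $k$, the actual mean differs from the mean used in $A_\lambda B_v(s)$ by at most $Ce^{-c\,\operatorname{dist}(k,[k_0,k_1])}$. Hence
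$$
G^{-1}A_\lambda B_v(s)\le\mathcal K_{\lambda uv}\le GA_\lambda B_v(s),\qquad\log G=C\sum_ke^{-c\,\operatorname{dist}(k,[k_0,k_1])}(1+|y_k|).\tag{6.5}
$$
By bounded distortion, $\mathbb P_z(\lambda uv)\asymp\mathbb P_z(\lambda u)\,\nu[v]$. Define
$$
F_-=e^{-C_2M}G^{-1}\sum_\lambda\mathbb P_z(\lambda)A_\lambda,\qquad F_+=\sum_v\nu[v]\sum_O\inf_{s\in O}B_v(s).
$$

For each $(\lambda,v,O)$, Lemma 6.3 supplies a word $u$, of conditional probability at least $e^{-CM}$, for which $s\in O$. A path belongs to only boundedly many of the resulting cylinders. Indeed, it determines $\lambda$, and there are boundedly many possible positions for $v$. Thus (6.5) gives $\mathcal K\ge F_-F_+$ if $C_2$ is large.

For the upper bound, use the original parsing. Call an outcome *bad* if $B_v(s)>2\inf_OB_v$, where $s\in O$. Under the density $B_v(s)$, this has probability at most
$$2\int_O\|\partial_sB_v\|_1\,ds\le C\eta w^{2/\delta}=o(1).$$
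After time $k_1$, the actual and reference means differ by $O(1)$ in Euclidean norm. The actual conditional law of $(Y_{k_1+1}^L,Z(L+\epsilon\zeta))$ therefore has a density with respect to $B_v(s)$ that is bounded in $L^2$. So bad outcomes have probability $o(1)$ under $\mathbb P_z$ as well.

Write $\mathcal K=\mathcal K_{\rm good}+\mathcal K_{\rm bad}$ accordingly. Then
$$\mathbb P_z(\mathcal K>2\mathcal K_{\rm good})\le2\int\mathcal K_{\rm bad}=o(1).$$
By (6.5), $\mathcal K_{\rm good}\le CG^2e^{C_2M}F_-F_+$. Finally, Markov's inequality gives $\log G\le CM$ with probability at least $9/10$. ∎

**Completion of the proof of Theorem 4.1.** In the truncated and perturbed model, mark each segment with conditional probability $F_-F_+/\mathcal K$. Take two copies of the states, the marks and $(Y_0,Y_\ell)$ that are conditionally independent given $Y_1^{\ell-1}$.

Suppose some segment is marked in both copies. At the first such segment, exchange the two exit states and everything after them. A marked segment has weight $F_-(z,y)F_+(y,z')$, so this is a measure-preserving involution. It carries $(Y_0,Y_\ell)$ to $(Y_0,Y_\ell')$. Therefore
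$$\beta(Y_0;Y_\ell\mid Y_1^{\ell-1})\le2\,\mathbb P(\text{no common mark}).$$

Each copy has the original unconditional law. By Lemma 6.4 and Azuma's inequality, each has $\mathcal K\le\Gamma F_-F_+$ on at least $2K/3$ segments, except with probability $e^{-cK}$. Both then satisfy this on at least $K/3$ common segments. Hence
$$
\mathbb P(\text{no common mark})\le2e^{-cK}+(1-\Gamma^{-2})^{K/3}=O(\ell^{-\infty}),
$$
because $\log\Gamma=O((\log\log\ell)^2)$.

Removing the truncation changes $\beta$ by $O(\ell^{-\infty})$. Let $p_\epsilon$ be the density of $(Y_0,Y_\ell,Y_1^{\ell-1})$ in the untruncated model. We have shown that $\|p_\epsilon-\bar p_\epsilon\|_1=O(\ell^{-\infty})$ for $\epsilon\in[\epsilon_0,2\epsilon_0]$.

For all $\epsilon\in[0,2\epsilon_0]$, the $j$th derivative of the mean vector in $\epsilon$ has norm at most $C_j\sqrt\ell K^j$. Gaussian moment bounds and Jensen's inequality verify the hypothesis of Lemma 6.1 with $b=K\sqrt\ell$, for every $k$. Take $O=[0,2\epsilon_0]$ and $O'=[\epsilon_0,2\epsilon_0]$. Then
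$$
\|p_0-\bar p_0\|_1\le O(\ell^{-\infty})+C_k(K\sqrt\ell\,\epsilon_0)^k=O(\ell^{-\delta k}).
$$
Since $k$ is arbitrary, this is (A2). ∎

### 6.4. Proof of Theorem 5.4

In this section $x_j$ denotes the $j$th iterate of $x$, and $b_j=2x_j-x_{j+1}\in\{0,1\}^4$ is its $j$th binary digit.

**Lemma 6.5.** *Let two orbits have digits $b_0^k$ and $(b')_0^k$, followed by the same point $x_{k+1}$. Then*
$$\sum_{i\le k}[Q(x_i')-Q(x_i)]=a+DQ(v)x_{k+1},$$
*where $a,v$ depend only on these digits and $|v|\le C$. Suppose the digits differ at the last $m\ge1$ positions and agree at the preceding one, if there is one. Then $|v|\ge2^{-m}/4$.*

*Proof.* The differences $x_i'-x_i$ depend only on the digits. Since $Q$ is quadratic, the formula holds with
$$
v=\sum_{i\le k}2^{-(k+1-i)}(x_i'-x_i)=\frac13\sum_{j\le k}2^{j-k}(1-4^{-j-1})(b_j'-b_j).
$$
In a coordinate where $b_k'\ne b_k$, this gives $3|v|\ge\frac34\bigl(1-\sum_{i\ge1,\,i\ne m}2^{-i}\bigr)=\frac342^{-m}$. ∎

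**Spectral gap.** Let $\mathcal L$ be the transfer operator. On the Fourier mode $\xi\in\mathbb Z^3$ in $\psi$, its $n$th power is, up to a constant of modulus one,
$$\mathcal L_\xi^nf=16^{-n}\sum_b e^{-i\xi\cdot Q_b}f_b .$$
Here $b$ ranges over inverse branches of order $n$, $f_b$ is $f$ composed with the branch, and $Q_b$ is the sum of $Q$ along it. Differentiation gives
$$
\|\nabla\mathcal L_\xi^nf\|_2\le2^{-n}\|\nabla f\|_2+C|\xi|\,\|f\|_2 .\tag{6.6}
$$

If $|k|\ge1/8$, divide the unit cube into cubes of side $1/\lceil|k|\rceil$ and apply Poincaré's inequality on each. This gives
$$\Bigl|\int e^{ik\cdot x}F\,dx\Bigr|\le(1-c)\|F\|_1+C|k|^{-1}\|\nabla F\|_1 .$$
Let $\xi\ne0$ and $n\ge2$. For each $b$, a fixed positive fraction of the branches $b'$ differ from $b$ in the last digit and agree in the preceding one. For these, Lemma 6.5 shows that $\xi\cdot(Q_{b'}-Q_b)$ is affine with gradient of length at least $|\xi|/8$.

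Expand $\|\mathcal L_\xi^nf\|_2^2$ as a sum over pairs of branches. Use the last inequality for these pairs and the trivial bound for the others. By Cauchy–Schwarz,
$$
\|\mathcal L_\xi^nf\|_2^2\le(1-c)\|f\|_2^2+C2^{-n}|\xi|^{-1}\|f\|_2\|\nabla f\|_2 .\tag{6.7}
$$

Choose $A$ large and then $n$ large. By (6.6) and (6.7), $\mathcal L_\xi^n$ strictly contracts $|\xi|^2\|f\|_2^2+A^{-2}\|\nabla f\|_2^2$, uniformly in $\xi\ne0$. For $\xi=0$, (6.6) gives contraction on functions of mean zero.

Hence $H^1(\mathsf X)$ has an equivalent Hilbert norm in which the constants are orthogonal to the mean-zero functions and $\mathcal L$ contracts the latter by some $\rho<1$. The norm can be chosen independently of $\theta$, which acts by translation. This proves exponential mixing. It also shows that the exterior square satisfies $\|\wedge^2\mathcal L\|\le\rho$.

**Part (a).** Let $\sigma\ge1$. For $k\in J$, put
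$$G_k=\exp\bigl(\sigma^{-2}(\langle Y_k,h\rangle-|h|^2/2)\bigr),$$
and put $G_k=1$ otherwise. Then $\|\log G_k\|_{C^1}\le\kappa_k:=C(1+|W_k|)/\sigma$. So multiplication by $G_k$ has norm at most $e^{C\kappa_k}$ on $H^1$, and $G_k\ge e^{-\kappa_k}$.

With $\mathcal A=\mathcal LG_{\ell-1}\cdots\mathcal LG_1\mathcal L$,
$$
\operatorname{Cov}\bigl(f(X_0),f'(X_\ell)\mid(Y_j)_{j\in J}\bigr)=\frac{\int f'\mathcal Af\int\mathcal A1-\int f'\mathcal A1\int\mathcal Af}{(\int\mathcal A1)^2}.
$$
The numerator is a matrix coefficient of $\wedge^2\mathcal A$. The covariance is therefore at most
$$C\rho^\ell e^{C\sum_k\kappa_k}\|f\|_{C^1}\|f'\|_{C^1}$$
in absolute value. Since $\mathbb Ee^{C\kappa_k}\le e^{C'/\sigma}$, its expectation decays exponentially when $\sigma$ is large. Taking $f=g(y_0\mid\cdot)$ and $f'=g(y_\ell\mid\cdot)$ and integrating over $y_0,y_\ell$ proves (A2).

Condition (A1) holds because the $\theta$-derivatives of the means grow polynomially. For the $j$th complex coordinate of the observations,
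$$\mathbb E_\theta\,Y_{1,j}\overline{Y_{0,j}}=e^{i\theta_j}\int e^{iQ_j}dx.$$
The integral is nonzero, because $Q_j$ ranges over an interval of length $2<\pi$. This gives (A3).

**Part (b).** Let $(x,\psi)$ be the true initial state and $m$ the true mean vector. Put $N=n+\lceil3\log_2n\rceil$. Consider alternatives $(x',\psi',\theta')$ of the following form:

- $x'$ is obtained by flipping the binary digits of $x$ according to a pattern $e\in(\{0,1\}^4)^N$;
- $\psi'-\psi$ lies in a fixed $n^{-3}$-net;
- $\theta'$ lies in a fixed $n^{-4}$-net of $\Theta$.

Let $m'$ be the mean vector of such an alternative, and let $\varphi_\sigma$ be the density of the noise. Except with probability $O(n^{-\infty})$ we have $|W_0^n|\le n$. On this event, rounding an arbitrary initial state and parameter to an alternative changes the conditional log-likelihood by $O(1)$. Therefore
$$
p_{\theta_0}(Y)\ge c\,16^{-N}n^{-9}\varphi_\sigma(Y-m),\qquad p_\theta(Y)\le C\,16^{-N}\sum_{e,\psi'}\varphi_\sigma(Y-m').
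$$

Take square roots of the likelihood ratio and use Markov's inequality. There are only polynomially many choices of $\psi'-\psi$, $\theta'$ and $(e_j)_{j\ge n}$. It therefore suffices to show, uniformly in these choices, that
$$
\sum_{e_0,\dots,e_{n-1}}\mathbb E\exp\bigl(-|m'-m|^2/8\sigma^2\bigr)=O(n^{-\infty})\tag{6.8}
$$
whenever the drift $\kappa=\theta'-\theta_0$ satisfies $|\kappa|\ge\frac12n^{-3/2}\log^4n$.

Let $E=\{j<n:e_j\ne0\}$ and $u_k=\psi_k'-\psi_k$. Write $\|\cdot\|$ for the distance to $2\pi\mathbb Z^3$. Since $b_j=2x_j-x_{j+1}$, we have $\sum_{k\le n}|x_k'-x_k|^2\ge|E|/10$. For small $\sigma$, the exponential in (6.8) is thus at most
$$\vartheta^{|E|}\exp\Bigl(-4\sum_k\|u_k\|^2\Bigr),\qquad\vartheta=e^{-1/(80\sigma^2)}.$$

Call a maximal interval $(k,k+t]$ of $[0,n)\setminus E$ a *gap*. By Lemma 6.5, for $0\le j\le t/2$,
$$u_{k+1+j}=\bar u+j\kappa+O(2^{-t/2}),\qquad\bar u=a+DQ(v)\bar x .$$
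Here $a,v$ depend only on the digits through $k$, and $\bar x$ is $x_{k+1}$ truncated to the digits in the gap. So the gap contributes a factor of at most $Ce^{-2\Xi}$, where
$$\Xi=\sum_{0\le j\le t/2}\|\bar u+j\kappa\|^2$$
depends only on the digits up to the end of the gap. We bound $\Xi$ in two ways.

First, for $t\ge4$ there is an integer $1\le i\le t/4$ with $\|i\kappa\|\ge c\min(1,t|\kappa|)$. Comparing terms that are $i$ apart gives
$$
\Xi\ge c\,t\min(1,t|\kappa|)^2 .\tag{6.9}
$$

Second, suppose the gap follows a run of $m_0\ge1$ elements of $E$. Given the digits through $k$, the point $x_{k+1}$ is uniform on the cube. Since $DQ(v)DQ(v)^\top=|v|^2\mathrm{Id}$, the vector $DQ(v)x_{k+1}$ has a density bounded by $C|v|^{-3}\le C8^{m_0}$, also modulo $2\pi$. Replacing $\bar x$ by $x_{k+1}$ and using Jensen's inequality,
$$
\mathbb E[e^{-\Xi}\mid b_0^k]\le C\max_j\mathbb E\bigl[e^{-ct\|a+j\kappa+DQ(v)x_{k+1}\|^2}\mid b_0^k\bigr]\le C8^{m_0}t^{-3/2}.\tag{6.10}
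$$

Apply (6.10) successively to the gaps that follow runs. Apply (6.9) to the remaining factor $e^{-\Xi}$ of the longest gap, whose length we call $t_*$.

The set $E$ is determined by its initial gap and by the length, possibly zero, of the gap after each of its elements. Each element carries $15$ possible patterns. Because $\sum_tt^{-3/2}<\infty$, the terms of (6.8) with $|E|=s$ sum to at most
$$Cn\,(C\vartheta)^s\max_{|E|=s}\exp\bigl(-c\,t_*\min(1,t_*|\kappa|)^2\bigr),$$
where the constants do not depend on $\sigma$.

Choose $\sigma_0$ so that $C\vartheta\le1/2$. The terms with $s\ge\log^2n$ then sum to $O(n^{-\infty})$. If $s<\log^2n$, then $t_*\ge n/(3\log^2n)$, and the exponential is at most $e^{-c\log^2n}$. This proves (6.8) and the theorem. ∎

## 7. Concluding remarks

For the hyperbolic flows considered here, any amount of noise makes the estimation problem regular, even though the orbits of nearby flows drift apart in time. With three neutral directions, regularity can depend on the noise level, and exponential mixing does not guarantee it.

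Several questions remain. We do not know whether (F2) can be dropped; our proof needs slips of size $\eta$ to occur with probability much larger than $\eta^2$. We have not treated two neutral directions, the critical case in the count of Section 1, or the intermediate noise levels in Theorem 5.4. Finally, our verification of (A1) relies on structural stability. It does not cover the parameters of the Lorenz system or general families of Young towers.
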